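\documentclass[a4paper,11pt,english]{smfart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,enumerate,smfthm,hyperref}
\theoremstyle{plain}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}
\renewcommand{\phi}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
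\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dev}{\operatorname{dev}}
\numberwithin{equation}{section}

\title[Energy cascade for Klein-Gordon]{Complete energy cascade for Klein-Gordon on the circle near a homoclinic orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frontmatter

\begin{abstract}
We study the long time dynamics of the Klein-Gordon equation
$$\partial_t^2u-\partial_x^2u-m^2u+u^{2p+1}=0,\qquad (t,x)\in\R\times\S^1 .$$
For $p\geq100$, almost every $m>0$ and every $E>0$, we construct a smooth solution of energy $E$ which sends all its energy to infinite frequency. For every $s>1$, its $H^s\times H^{s-1}$ norm is at least $c|t|^{(s-1)/100}$ at all times. The initial datum is a trigonometric polynomial and can be taken arbitrarily small. For every $p\geq2$ we obtain arbitrarily large finite growth of high Sobolev norms from small data. The linear frequencies are non resonant. The mechanism is an Arnold diffusion through infinitely many modes, in which the solution turns infinitely often along the orbits homoclinic to the origin.
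\end{abstract}

\keywords{Klein-Gordon equation, homoclinic orbit, Arnold diffusion, growth of Sobolev norms, weak turbulence.}
\subjclass{37K45, 35L71, 35B40, 37J40}
\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{General introduction}
Let $\S^1=\R/2\pi\Z$. This article is about the real solutions of
\begin{equation}\label{kg}\tag{KG}
\partial_t^2u-\partial_x^2u-m^2u+u^{2p+1}=0,\qquad (t,x)\in\R\times\S^1,
\end{equation}
where $m>0$ and $p\geq1$ is an integer. Set $\X^s=H^s(\S^1)\times H^{s-1}(\S^1)$ and $\X=\X^1$. The equation has a global flow $\Phi^t$ on $\X$, whose trajectories are bounded in $\X$ (see \cite[Section 2]{GJT1}). Since $H^1(\S^1)$ is an algebra, each map $\Phi^t$ is smooth, and it preserves $\X^s$ for $s\geq1$.

The potential in \eqref{kg} is a double well. Close to its minima $\pm m^{1/p}$, and for most values of $m$, the known results are stability results: KAM theory provides quasi-periodic solutions \cite{Wayne,Posch}, and Birkhoff normal forms prevent energy transfers for very long times \cite{Bam,BG}. The top of the barrier, $u=0$, is an unstable equilibrium with two homoclinic orbits which do not depend on $x$.

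B. Gr\'ebert, T. J\'ez\'equel and L. Thomann \cite{GJT1} studied the neighbourhood of these orbits, on a general compact manifold. They constructed a large family of solutions which make one turn along a homoclinic orbit and then converge to the center manifold of the origin. They also showed that the linearized equation has orbits homoclinic to invariant tori of any dimension. In \cite{GJT2} they followed some solutions of negative energy during a logarithmic number of turns.

Here we ask what infinitely many turns can do to a solution. We show that they can carry it along a chain of these tori which goes to infinity in frequency, so that in the limit no energy is left in any fixed non constant mode.

\subsection{A first motivation: growth of Sobolev norms}
J. Bourgain \cite{Bou00} asked whether a Hamiltonian PDE on a compact domain can have a solution which is bounded in the energy space and unbounded in a higher Sobolev space, and how fast such a growth can be. He gave examples for equations modified for that purpose \cite{Bou96}. For the cubic Schr\"odinger equation on $\mathbb T^2$, arbitrarily large finite growth is due to Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT}; see also Guardia-Kaloshin \cite{GK}. Unbounded trajectories were then found for the resonant system \cite{Hani}, on $\R\times\mathbb T^d$ \cite{HPTV}, and for the Szeg\H{o} equation \cite{GG}.

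Very recently X. Chen constructed unbounded trajectories for two cubic equations on tori. For the half-wave equation \cite{Chen1} the growth is exponential, and the solutions belong to $H^s$ for $s<3/2$. For the Schr\"odinger equation on $\mathbb T^2$ \cite{Chen2}, there is for each $s>1$ a datum in $H^s$ whose $H^s$ norm tends to infinity, more slowly than any power of $t$.

These works rely on resonances between the linear frequencies. The same is true of the finite growth obtained by F. Giuliani \cite{Giu} for wave equations on the circle with a specially chosen potential. For \eqref{kg} and almost every $m$, the frequencies $\sqrt{n^2-m^2}$ are strongly non resonant. We know of no earlier example of an unbounded Sobolev trajectory for an equation $\partial_t^2u-\partial_x^2u+f(u)=0$ on the circle with a coercive energy.

\subsection{A second motivation: Arnold diffusion}
In finite dimension, V. I. Arnold \cite{Arn} discovered that actions can drift under a succession of homoclinic excursions. The effect of one excursion is described by the scattering map of Delshams-de la Llave-Seara \cite{DLS}, and Gidea-de la Llave-Seara \cite{GLS} showed that very little has to be known about the motion between two excursions.

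For a loop to a saddle-center, L. Lerman \cite{Ler} proved that transverse homoclinic orbits appear as soon as the linear scattering matrix is not a rotation. See also \cite{MHO,GLT}, and \cite{GR} for the link with the reflection coefficient of a Schr\"odinger operator. In infinite dimension, Arnold diffusion was obtained for lattices of pendula by Giuliani-Guardia \cite{GiGu}, and chaotic exchanges between finitely many resonant modes of a PDE, over finite times, in \cite{GGMP}.

We borrow the general scheme from these works, and Lemma \ref{lem.trans} below is a version of Lerman's transversality. The new difficulty is that each turn radiates into all the modes, and that nothing disperses on a circle. This radiation could destroy the transversality after finitely many turns, and there is no Poincar\'e recurrence to appeal to. We overcome this by steering, at frequency scale $N$, all the modes $n\leq6N$ at once.

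\subsection{The Hamiltonian and the homoclinic orbit}
We write $\la f\ra=\frac1{2\pi}\int_{\S^1}f$ and $f_c=f-\la f\ra$. The conserved energy is
$$H=\Big\la\frac12\big((\partial_tu)^2+(\partial_xu)^2-m^2u^2\big)+\frac{u^{2p+2}}{2p+2}\Big\ra .$$
The homoclinic solutions are $\pm\alpha$, where
$$\alpha(t)=m^{1/p}(p+1)^{1/(2p)}\big(\cosh(pmt)\big)^{-1/p}.$$
Together with the origin they form the figure eight
$$\K=\big\{\pm(\alpha(t),\dot\alpha(t)),\ t\in\R\big\}\cup\{0\}\subset\R^2\subset\X,$$
on which $H=0$.

\subsection{The main results}
Let $P_\lambda$ be the Fourier projector on the frequencies $|n|\leq\lambda$.

\begin{theo}\label{thm1}
Let $p\geq100$. For almost every $m>0$ and every $E>0$, there is a smooth solution $u$ of \eqref{kg} of energy $E$, such that $u(0)$ is a trigonometric polynomial, $\partial_tu(0)=0$, and the following holds.
\begin{enumerate}[(i)]
\item The whole energy goes to infinite frequency: with $\lambda=|t|^{1/100}$, as $t\to\pm\infty$,
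$$\|P_\lambda(u_c,\partial_tu_c)(t)\|_{\X}\longrightarrow0,\qquad \frac12\big\|(1-P_\lambda)(\partial_xu,\partial_tu)(t)\big\|^2_{L^2}\longrightarrow E .$$
\item For every $s>1$ there is $c>0$ such that
$$\|(u,\partial_tu)(t)\|_{\X^s}\geq c\,|t|^{(s-1)/100}\qquad\text{for all }t .$$
\item As $t\to\pm\infty$, $\|u_c(t)\|_{L^\infty}\to0$ and $\dist\big((\la u\ra,\la\partial_tu\ra),\K\big)\to0$.
\end{enumerate}
Moreover, these solutions can be chosen so that, when $E\to0$, the initial datum tends to $0$ in every $\X^s$ and $\sup_t\dist_\X\big((u,\partial_tu)(t),\K\big)\leq C\sqrt E$.
\end{theo}

Thus the trajectory has no accumulation point in $\X$, and all its weak accumulation points have zero energy. In \cite[Theorem 1.1]{GJT1}, the non constant part of the datum is given, and the mean is adjusted so that the solution converges to the center manifold. Our next result has the same form and the opposite conclusion.

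\begin{theo}\label{thm2}
Let $p\geq100$. There is $m_0>0$ such that, for almost every $m\in(0,m_0)$ and every $\eps\in(0,1]$, the following holds. In the space of even pairs with zero mean in $\X$, there is a nonempty open set $\mathcal O$, contained in the ball of radius $C\eps$, with this property: for each $(f_0,f_1)\in\mathcal O$ one can find $\mu\in[-\eps^2,\eps^2]$ such that the solution with datum $(\mu+f_0,f_1)$ has energy $E>0$ and satisfies (i), (ii), (iii) for positive times.
\end{theo}

For smaller powers, the same construction runs during a long finite time.

\begin{theo}\label{thm3}
Let $2\leq p<100$ and $s>\frac{p+99}{2p-1}$. For almost every $m>0$ and every $K>1$, there are a smooth solution of \eqref{kg} and a time $t>0$ such that
$$\|(u,\partial_tu)(0)\|_{\X^s}\leq1/K,\qquad \|(u,\partial_tu)(t)\|_{\X^s}\geq K .$$
\end{theo}

\begin{rema}
By scaling, the length of the circle plays no role. Taking solutions which depend on one variable, we get Theorems \ref{thm1} and \ref{thm3} on every flat torus and on every Riemannian product $\S^1\times M'$ with $M'$ compact. We do not treat general surfaces.
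\end{rema}

\begin{rema}
The number 100 is not optimized. A large $p$ makes the flow near the origin almost linear during the long time that the phases need to decorrelate. We do not know whether Theorem \ref{thm1} holds for small $p$. The case $p=1$ escapes the method for another reason: the linearized equation around $\alpha$ is then reflectionless, see \eqref{rn}.
\end{rema}

\subsection{Plan of the paper}
Section \ref{Sect.2} introduces the coordinates and the non resonance condition. In Section \ref{Sect.3} we study the linearized equation around $\alpha$ and the first nonlinear correction. Section \ref{Sect.4} explains the strategy and describes one turn. In Section \ref{Sect.5} we choose the successive turns and prove the three theorems. The appendix contains a lemma on almost additive sequences.

\begin{enonce*}{Notations}
The constants $c,C>0$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $m$ and $p$. We write $C_p$ for a constant which depends only on $p$. Lebesgue norms on $\S^1$ refer to the normalized measure. For a sequence $z=(z_n)_{n\geq1}$, $\|z\|$ is the $\ell^2$ norm and $|z|$ is the sequence $(|z_n|)_{n\geq1}$. We set $g(u)=u^{2p+1}$ and $\chi(t)=\e^{-m|t|}$.
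\end{enonce*}

\section{Preliminaries: coordinates and small divisors}\label{Sect.2}

\subsection{Scaling and coordinates}
Let $k\geq1$ be an integer. If $\tilde u$ solves \eqref{kg} with parameter $m/k$, then
\begin{equation}\label{scaling}
u(t,x)=k^{1/p}\,\tilde u(kt,kx)
\end{equation}
solves it with parameter $m$. This transformation maps one figure eight to the other and multiplies the energy by $k^{2+2/p}$. Until Subsection \ref{Sect.end} we can therefore work under

\begin{assumption}\label{A1}
We have $p\geq2$ and $0<m<m_0$, where $m_0=m_0(p)\leq1/10$ is fixed in Section \ref{Sect.3}.
\end{assumption}

We only consider solutions which are even in $x$. With $e_n=\sqrt2\cos nx$ and $\om_n=\sqrt{n^2-m^2}$, we write $u=q+U$, where $q=\la u\ra$ and $U=\sum_{n\geq1}U_ne_n$, and we set
$$\xi=mq+\dot q,\qquad \eta=mq-\dot q,\qquad z_n=\dot U_n+i\om_nU_n .$$
Then $(\xi,\eta,z)\in\R^2\times\ell^2$ are coordinates on the even part of $\X$, in which
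\begin{equation}\label{syst}
\dot\xi=m\xi-\la g(u)\ra,\qquad \dot\eta=-m\eta+\la g(u)\ra,\qquad \dot z_n=i\om_nz_n-\la g(u)e_n\ra,
\end{equation}
\begin{equation}\label{energy}
2H=\|z\|^2-\xi\eta+\frac1{p+1}\la u^{2p+2}\ra .
\end{equation}
We write $\e^{i\om t}z$ for the sequence $(\e^{i\om_nt}z_n)_{n\geq1}$.

\subsection{The non resonance condition}

\begin{assumption}\label{A2}
There is $c>0$ such that, for all $L\geq2$ and all integers $(j_n)_{2\leq n\leq L}$ with $1\leq\sum|j_n|\leq6$,
$$\dist\Big(\sum_{2\leq n\leq L}j_n\om_n,\ \om_1\Z\Big)\geq cL^{-45}.$$
\end{assumption}

\begin{lemm}\label{lem.dio}
Assumption \ref{A2} holds for almost every $m\in(0,1/10)$.
\end{lemm}

\begin{proof}
We follow the Vandermonde argument of \cite{Bam} and keep track of the exponents. Consider
$$f(\mu)=\sum_{1\leq n\leq L}j_n\sqrt{n^2-\mu},\qquad \mu=m^2\in(0,1/100),$$
where $j_1\in\Z$. We may assume $|j_1|\leq8L$, since otherwise $|f|\geq1$. Let $n_1<\dots<n_r$ be the indices with $j_n\neq0$, and $x_i=\om_{n_i}^{-2}$. The derivative $f^{(k)}$ is a nonzero constant times $\sum_ij_{n_i}\om_{n_i}x_i^k$. Combine these sums with the coefficients of the polynomial $\prod_{i\geq2}(x-x_i)$, which are bounded. Since $x_1-x_i\geq cn_1^{-3}$, we get
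$$\max_{0\leq k<r}|f^{(k)}(\mu)|\geq c\,\om_{n_1}\prod_{i\geq2}(x_1-x_i)\geq\gamma:=c\,n_1^{4-3r},$$
with absolute constants.

The functions $f^{(k)}$ belong to a fixed semi-algebraic family, so each set $\{|f^{(k)}|\geq\gamma\}$ is a union of a bounded number of intervals. Recall that if $|f^{(k)}|\geq\gamma$ on an interval and $k\geq1$, then the part of this interval where $|f|\leq y$ has measure at most $C_k(y/\gamma)^{1/k}$ (see {\it e.g.} \cite{CCW}). Take $y=L^{-45}$ with $L$ large, so that $y<\gamma$ in both cases below.

If $j_1=0$, then $r\leq6$ and $\gamma\geq cL^{-14}$. The set $\{|f|\leq L^{-45}\}$ has measure $O(L^{-31/5})$, and there are $O(L^6)$ such functions. If $j_1\neq0$, then $r\leq7$ and $n_1=1$. The measure is $O(L^{-45/6})$, and there are $O(L^7)$ such functions. The total measure is $O(L^{-1/5})$. We conclude by the Borel-Cantelli lemma along the powers of 2, after removing the countably many zeros of the functions $f$.
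\end{proof}

\section{The linearized equation and its first correction}\label{Sect.3}

Set
$$V=g'(\alpha)=\frac{(2p+1)(p+1)m^2}{\cosh^2(pmt)},\qquad G=\frac12g''(\alpha)=p(2p+1)\alpha^{2p-1}.$$
Observe that $G>0$, $\dot V=2G\dot\alpha$ and $\alpha\asymp\chi$.

\subsection{Linear scattering}
Let $\psi_n(t)=\e^{i\om_nt}\phi_n(t)$ be the solution of
$$\ddot\psi_n+(\om_n^2+V)\psi_n=0$$
such that $\phi_n\to1$ as $t\to-\infty$.

\begin{lemm}\label{lem.jost}
If $m_0$ is small enough, the following holds for all $n\geq1$.
\begin{enumerate}[(i)]
\item The function $\phi_n$ is holomorphic in the strip $|\Im t|\leq1/(pm)$, where $|\phi_n-1|\leq C_pm/n$. In particular $|\dot\phi_n|\lesssim1/n$ on $\R$.
\item There are $A_n,R_n\in\mathbb C$ such that, if $\psi_n^\infty=\e^{i\om_nt}$ for $t<0$ and $\psi_n^\infty=A_n\e^{i\om_nt}+R_n\e^{-i\om_nt}$ for $t>0$, then $\om_n|\psi_n-\psi_n^\infty|+|\dot\psi_n-\dot\psi_n^\infty|\lesssim\chi^{2p}$.
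\item With $r_n=|R_n|$, we have $|A_n|^2=1+r_n^2$ and
\begin{equation}\label{rn}
0<r_n=\frac{\sin(\pi/p)}{\sinh\big(\pi\om_n/(pm)\big)}\leq\e^{-3n}.
\end{equation}
\end{enumerate}
\end{lemm}

\begin{proof}
For $|y|\leq1$ we have $\Re\cosh(x+iy)\geq\cos(1)\cosh x$. Hence $\int|V|\leq C_pm$ on each horizontal line of the strip, and (i) follows by iterating
$$\phi_n(t)=1-\int_0^{+\infty}\frac{1-\e^{-2i\om_ns}}{2i\om_n}\,(V\phi_n)(t-s)\dd s .$$
The Duhamel formula and $V\lesssim\chi^{2p}$ give (ii). The Wronskian $\Im(\overline{\psi_n}\dot\psi_n)=\om_n$ is constant, whence $|A_n|^2=1+r_n^2$.

In the variable $x=pmt$ the equation reads $-\psi''-l(l+1)\cosh^{-2}(x)\psi=k^2\psi$, with $l=1+1/p$ and $k=\om_n/(pm)$. The transmission probability for this potential is
$$|A_n|^{-2}=\frac{\sinh^2\pi k}{\sinh^2\pi k+\sin^2\pi l},$$
see \cite[Section 25, Problem 4]{LL}. This proves \eqref{rn}.
\end{proof}

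Along a homoclinic orbit we describe $U$ by its {\it amplitudes}
$$Z_n=\overline{\psi_n}\,\dot U_n-\overline{\dot\psi_n}\,U_n .$$
By the Wronskian identity,
\begin{equation}\label{UZ}
U_n=\om_n^{-1}\Im(Z_n\psi_n),\qquad \dot U_n=\om_n^{-1}\Im(Z_n\dot\psi_n),
\end{equation}
so that $|Z_n|\asymp|z_n|$. If $u$ solves \eqref{kg}, then
\begin{equation}\label{eqZ}
\dot Z_n=-\overline{\psi_n}\,\la Fe_n\ra,\qquad F:=g(q+U)-g(q)-VU .
\end{equation}
Let $S_n\zeta=A_n\zeta-\overline{R_n\zeta}$. By (ii),
\begin{equation}\label{match}
z_n=\e^{i\om_nt}Z_n+O(\chi^{2p}|Z_n|)\ \ \text{for }t<0,\qquad z_n=\e^{i\om_nt}S_nZ_n+O(\chi^{2p}|Z_n|)\ \ \text{for }t>0 .
\end{equation}
The linear change of $|z_n|^2$ during a turn is thus the real quadratic form $\cA_n(\zeta)=|S_n\zeta|^2-|\zeta|^2$. With $\vartheta_n=\arg(A_nR_n)$,
\begin{equation}\label{An}
\cA_n(\rho\e^{i\theta})=2r_n\rho^2\big(r_n-|A_n|\cos(2\theta+\vartheta_n)\big).
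\end{equation}
Its norm is at most $3r_n$. Since $0<r_1<|A_1|$, the function $\theta\mapsto\cA_1(\e^{i\theta})$ has a {\it simple zero}. We fix one and call it $\theta_*$.

\subsection{The quadratic correction}
For a finitely supported sequence $\zeta$, define
$$U^\zeta(t)=\sum_n\om_n^{-1}\Im\big(\zeta_n\psi_n(t)\big)e_n,\qquad B_n(\zeta)=-\int_\R G\,\overline{\psi_n}\,\la(U^\zeta)^2e_n\ra\dd t,$$
and $\cC(\zeta)=\Re\sum_n\overline{\zeta_n}B_n(\zeta)$.

To expand these expressions, write $\zeta_n=\rho_n\e^{i\theta_n}$, and extend the notation to negative indices by $\om_{-n}=-\om_n$, $\theta_{-n}=-\theta_n$, $\psi_{-n}=\overline{\psi_n}$. All other real sequences are extended evenly. We call {\it triad} a triple $\bn=(n_1,n_2,n_3)$ of nonzero integers such that one of the $|n_i|$ is the sum of the two others. It is {\it principal} if $n_1+n_2+n_3=0$. We set
$$\Omega_\bn=\om_{n_1}+\om_{n_2}+\om_{n_3},\qquad \mu_\bn=\min_i|n_i|,\qquad I_\bn=\int_\R G\,\psi_{n_1}\psi_{n_2}\psi_{n_3}\dd t .$$
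The mean $\la e_ke_le_n\ra$ equals $1/\sqrt2$ if $(k,l,n)$ is a triad, and $0$ otherwise. Expanding and symmetrizing, we get for every real sequence $D$
\begin{equation}\label{triads}
\sum_{n\geq1}D_n\Re\big(\e^{-i\theta_n}B_n(\zeta)\big)=\frac1{24\sqrt2}\sum_\bn c_\bn(D)\,I_\bn\,\e^{i(\theta_{n_1}+\theta_{n_2}+\theta_{n_3})},
\end{equation}
where
$$c_\bn(D)=\frac{\om_{n_1}D_{n_1}\rho_{n_2}\rho_{n_3}+\om_{n_2}D_{n_2}\rho_{n_1}\rho_{n_3}+\om_{n_3}D_{n_3}\rho_{n_1}\rho_{n_2}}{\om_{n_1}\om_{n_2}\om_{n_3}} .$$

\begin{lemm}\label{lem.triad}
Let $I_0=\int_\R G$. If $m_0$ is small enough, then $|I_\bn|\geq I_0/2$ for principal triads, and $|I_\bn|\leq I_0/4$ for the others. Moreover, set $\zeta(\tau)=\e^{i\om\tau}\zeta$ and $v=(\rho_n/n)_{n\geq1}$. Then
\begin{equation}\label{boundC}
|\cC(\zeta(\tau))|+\Big|\frac{\mathrm d}{\mathrm d\tau}\cC(\zeta(\tau))\Big|\lesssim\|v\|^3,
\end{equation}
\begin{equation}\label{boundB}
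\Big|\frac{\mathrm d}{\mathrm d\tau}\sum_{n\geq1}D_n\Re\big(\e^{-i(\theta_n+\om_n\tau)}B_n(\zeta(\tau))\big)\Big|\lesssim\|D\|\,\|v\|^2 .
\end{equation}
\end{lemm}

\begin{proof}
We have $|n-\om_n|\leq m^2/|n|$. Hence $|\Omega_\bn|\leq3m^2/\mu_\bn$ for a principal triad, and by Lemma \ref{lem.jost}
$$|I_\bn-I_0|\leq C_pmI_0+|\Omega_\bn|\int_\R|t|G\dd t\leq C_pmI_0 .$$
For the other triads $|n_1+n_2+n_3|\geq2\mu_\bn$, so $|\Omega_\bn|\geq\mu_\bn\geq1$. Moving the line of integration to the boundary of the strip gives $|I_\bn|\leq C_pI_0\e^{-|\Omega_\bn|/(pm)}$. This proves the first claim, and also
$$(|\Omega_\bn|+\Omega_\bn^2)\,|I_\bn|\lesssim1/\mu_\bn\qquad\text{for all triads.}$$

For nonnegative sequences $x,y,w$ we have $\sum_\bn\mu_\bn^{-1}x_{n_1}y_{n_2}w_{n_3}\lesssim\|x\|\|y\|\|w\|$. Indeed, one applies the Cauchy-Schwarz inequality first with the smallest index fixed, and then to that index. Now \eqref{boundB} follows from \eqref{triads}. So does \eqref{boundC}, because $\cC$ corresponds to $D=\rho$ and $|c_\bn(\rho)|\lesssim|\Omega_\bn|v_{n_1}v_{n_2}v_{n_3}$.
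\end{proof}

\section{One turn along the homoclinic orbit}\label{Sect.4}

We consider states whose energy $\eps^2/2$ is spread over the modes $n\asymp N$, except for a small amount which is kept in the mode 1. The construction has four steps.
\begin{enumerate}
\item Such a state is small in $L^\infty$, so that near the origin the flow is almost linear. By tuning the unstable coordinate, we decide how long the solution waits there, and which of the two loops it then takes. (Subsection \ref{Sect.wait})
\item Along the loop the amplitudes undergo the linear map $S$, which matters only for the lowest modes, and the correction $\pm B$, whose sign is that of the loop. If the phase of the mode 1 is close to $\theta_*$, the unstable coordinate can be tuned again after the turn. (Subsections \ref{Sect.loop} and \ref{Sect.trans})
\item This leaves an arithmetic progression of waiting times, along which the other phases behave like independent random variables. We select a time and a sign which bring the solution closer to a prescribed torus. (Subsections \ref{Sect.dist} and \ref{Sect.choice})
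\item We move the torus slowly from the scale $N$ to the scale $3N/2$, and repeat. (Subsection \ref{Sect.iter})
\end{enumerate}

\subsection{Parameters, profiles and arcs}
Let $\kappa=1/100$. Given real numbers $\eps$ and $N$, set
$$\nu=\eps N^{-1/2},\quad a=\eps N^{-1+\kappa},\quad \delta=\eps N^{-4/3},\quad b=\eps aN^{-5/3},\quad \ell=\eps^2N^{-4},\quad T=N^{91}.$$
Here $\nu$ will be the size of $U$ in $L^\infty$, and $a$ its size in $L^2$. The distance to the torus will be at most $\delta$, the accuracy of our description of a turn will be about $b$, and the waiting time about $T$.

\begin{assumption}\label{A3}
We have $0<\eps\leq1$, $N\geq N_*$ where $N_*=N_*(m,p)$ is large enough, and
$$\ln(1/\eps)\leq N^{\kappa/2},\qquad \nu^{2p}\leq\eps N^{-100}.$$
\end{assumption}

The last inequality is automatic when $p\geq100$. From now on Assumptions \ref{A1}, \ref{A2} and \ref{A3} are in force, and $o(\cdot)$ refers to $N\to\infty$, uniformly in everything but $m$ and $p$. We often use
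$$\nu^{2p}\leq\nu^4=o(a^2),\qquad a^3+\eps^2N^{-3}+a\nu^{2p}\lesssim b,\qquad \e^{-N^\kappa}\leq\eps N^{-100}.$$

\begin{defi}\label{def.profile}
A {\it profile} is a nonnegative sequence $\rho^\star$ such that $\|\rho^\star\|\leq2\eps$ and
$$\frac a2\leq\rho_1^\star\leq2a,\qquad \rho_n^\star=0\ \text{ for }2\leq n<\frac N2,\qquad \frac\nu4\leq\rho_n^\star\leq\nu\ \text{ for }N\leq n\leq4N .$$
A sequence $z$ is {\it admissible} if $\big\||z|-\rho^\star\big\|\leq\delta$ for some profile $\rho^\star$.
\end{defi}

An admissible sequence satisfies $\|z\|\asymp\eps$, $|z_n|\asymp\nu$ for $N\leq n\leq4N$, and
\begin{equation}\label{adm}
|z_1|\asymp a,\qquad \sum_{n\geq2}\frac{|z_n|^2}{n^2}=o(a^2),\qquad \sum_{n\geq1}\frac{|z_n|}n\lesssim\nu,\qquad \cE(z):=\sum_{n\geq2}r_n|z_n|^2\lesssim\delta^2 .
\end{equation}

\begin{defi}
An {\it arc} (at scale $N$) is a $\mathcal C^1$ graph $\Gamma=\{(\xi,\eta(\xi),z(\xi)),\ |\xi|\leq\ell\}$ such that
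$$|\eta|\leq2\nu,\qquad |\partial_\xi\eta|+\|\partial_\xi z\|\leq N .$$
We set $z^\Gamma=z(0)$.
\end{defi}

On an arc, $\|z-z^\Gamma\|\leq\eps^2N^{-3}$. If $z^\Gamma$ is admissible, \eqref{energy} gives
\begin{equation}\label{energyarc}
2H=\|z^\Gamma\|^2+O(\eps^3N^{-3})\qquad\text{on }\Gamma .
\end{equation}

\subsection{The passage near the origin}\label{Sect.wait}
We label the solutions starting on an arc by their initial coordinate $\xi_0\in[-\ell,\ell]$. We denote by $(\xi',\eta',z')$ the derivative of $(\xi,\eta,z)$ with respect to $\xi_0$, at fixed time.

\begin{lemm}\label{lem.wait}
Let $\Gamma$ be an arc with $z^\Gamma$ admissible, $\s=\pm1$, and $T/2\leq t_-<t_+\leq2T$. There are a compact interval $J\subset[-\ell,\ell]$ and a continuous map $t_e:J\to[t_-,t_+]$, which sends the two endpoints of $J$ to $t_-$ and $t_+$, such that the following holds for $\xi_0\in J$. For $0\leq t\leq t_e$,
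\begin{equation}\label{wait1}
|\xi|\leq\nu,\qquad|\eta|\leq2\nu,\qquad\|z(t)-\e^{i\om t}z^\Gamma\|\leq2\eps^2N^{-3},
\end{equation}
and at time $t_e$,
\begin{equation}\label{wait2}
\xi=\s\nu,\qquad|\eta|\lesssim\nu^{2p+1},\qquad\xi'\neq0,\qquad|\eta'|+\|z'\|\lesssim\nu^{2p}|\xi'| .
\end{equation}
\end{lemm}

\begin{proof}
Let $t_e(\xi_0)$ be the minimum of $3T$ and of the first time when $|\xi|=\nu$.

$\bullet$ As long as \eqref{wait1} holds, \eqref{adm} gives $\|u\|_{L^\infty}\lesssim\nu$, so the nonlinear terms in \eqref{syst} are $O(\nu^{2p+1})$. Since $T\nu^{2p+1}\leq\eps^2N^{-9}$, a continuity argument proves \eqref{wait1} up to time $t_e$. It also gives $|\eta(t)|\lesssim\nu\e^{-mt}+\nu^{2p+1}$.

$\bullet$ We have $\nu^{2p+1}=o(\ell)$. Hence $|\xi|$ grows exponentially when $\ell\leq|\xi|\leq\nu$, and the exit is transverse. It follows that $t_e$ is continuous, and that the sign of $\xi(t_e)$ is locally constant on $\{t_e<3T\}$. The two solutions with $\xi_0=\pm\ell$ leave before the time $C\ln(\nu/\ell)<T/2$, with opposite signs. On the component of $\{t_e<3T\}$ which contains $\s\ell$, the sign is therefore $\s$, and $t_e$ takes all values in $[T/2,3T)$. This component contains a suitable $J$.

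$\bullet$ In the linearization of \eqref{syst}, the coupling terms have norm $O(\nu^{2p})$. The ratio $R=(|\eta'|+\|z'\|)/|\xi'|$ satisfies $R(0)\leq N$. As long as $R\leq2N$, the function $|\xi'|$ increases and, almost everywhere,
$$\dot R\leq-mR+C\nu^{2p}(1+R)^2\leq-\frac m2R+C\nu^{2p}.$$
Thus $R(t)\leq N\e^{-mt/2}+C\nu^{2p}$ up to time $t_e$. Since $N\e^{-mT/4}\leq\nu^{2p}$, we obtain \eqref{wait2}.
\end{proof}

\subsection{The passage along the loop}\label{Sect.loop}
Let $T_0$ be the large positive time defined by $(m\alpha+\dot\alpha)(-T_0)=\nu$. Then
$$\chi(T_0)\asymp\nu,\qquad T_0\leq N,\qquad (m\alpha-\dot\alpha)(-T_0)=O(\nu^{2p+1}),\qquad (m\alpha-\dot\alpha)(T_0)=\nu .$$
We work on $[-T_0,T_1]$, where $|T_1-T_0|\leq1$. On this interval $\nu\lesssim\chi$.

The equation $\ddot y+(V-m^2)y=0$ has the solution $\dot\alpha=O(\chi)$. Since $V$ is integrable, all its solutions are $O(1/\chi)$, together with their derivatives. Its propagator from time $s$ to time $t$ is therefore $O\big(1/(\chi(s)\chi(t))\big)$. By the Duhamel formula, if
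$$\ddot y+(V-m^2)y=O(a^2\chi^3),\qquad (y,\dot y)(-T_0)=O(\nu^{2p+1}),$$
then
\begin{equation}\label{ode}
|y|+|\dot y|\lesssim a^2/\chi .
\end{equation}

For an admissible sequence $\zeta$, we set $\zeta^\flat=\one_{n\leq N^2}\,\zeta$. We measure the concentration of the corresponding free wave by the number $\cM=\cM(\zeta)\geq1$ defined by
\begin{equation}\label{defM}
\cM^2=1+a^{-6}\int_\R\chi(t)\,\Big\|\sum_{n\leq N^2}\om_n^{-1}\Im(\zeta_n\e^{i\om_nt})e_n\Big\|_{L^6}^6\dd t .
\end{equation}
It will be bounded on average. In the worst case, \eqref{adm} gives
\begin{equation}\label{worst}
\cM\lesssim\nu^2/a^2\leq N,\qquad\text{hence}\qquad a^3\cM\lesssim b\cM\lesssim aN^{-2/3}\leq\delta .
\end{equation}

\begin{prop}\label{prop.loop}
Let $\zeta$ be admissible and $\s=\pm1$. Let $u$ be a solution such that, at time $-T_0$,
$$\xi=\s\nu,\qquad|\eta|\lesssim\nu^{2p+1},\qquad\|z-\e^{-i\om T_0}\zeta\|\leq2\eps^2N^{-3}.$$
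Then on $[-T_0,T_1]$
\begin{equation}\label{loop0}
|q-\s\alpha|+|\dot q-\s\dot\alpha|\lesssim\frac{a^2}\chi,\qquad\|Z-\zeta\|\lesssim a\nu,\qquad\|U\|_{L^2}\lesssim a,\qquad\|U\|_{L^\infty}\lesssim\nu .
\end{equation}
The final amplitudes $w=Z(T_1)$ satisfy
\begin{equation}\label{loop1}
|w_1-\zeta_1|\lesssim a^2,\qquad\|w-\zeta\|^2\lesssim a^4\cM,\qquad\|w-\zeta-\s B(\zeta^\flat)\|\lesssim b\cM,
\end{equation}
and
\begin{equation}\label{loop2}
(\xi\eta)(T_1)=\sum_{n\geq1}\cA_n(w_n)+2\s\,\cC(\zeta^\flat)+O(ab\cM).
\end{equation}
In particular,
\begin{equation}\label{loop3}
(\xi\eta)(T_1)=\cA_1(\zeta_1)+O(a^2N^{-2/3}).
\end{equation}
\end{prop}

\begin{proof}
The equation is odd, $B$ is even and $\cC$ is odd, so we may take $\s=1$.

$\bullet$ {\it Rough bounds.} By \eqref{match}, $\|Z(-T_0)-\zeta\|\lesssim\eps^2N^{-3}$. As long as $|q-\alpha|+\|Z-\zeta\|\leq a$, the bounds on $U$ in \eqref{loop0} follow from \eqref{UZ} and \eqref{adm}, and $|q|+|U|\lesssim\chi$. Since $\la U\ra=0$ and $p\geq2$,
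$$\la g(u)\ra=g(\alpha)+V(q-\alpha)+O(a^2\chi^3).$$
So \eqref{ode} applies to $q-\alpha$ and gives the first bound in \eqref{loop0}. By Taylor's formula, the function $F$ of \eqref{eqZ} then satisfies
\begin{equation}\label{F3}
|F-GU^2|\lesssim\chi\,(a^2|U|+|U|^3).
\end{equation}
Hence $\|F\|_{L^2}\lesssim a\nu\chi$ and $\|F\|_{L^1}\lesssim a^2\chi$. By \eqref{eqZ}, $\|Z-\zeta\|\lesssim a\nu$ and $|Z_1-\zeta_1|\lesssim a^2$. As $a\nu+a^2/\nu=o(a)$, these bounds hold on the whole interval.

$\bullet$ {\it Expansion of the amplitudes.} Set $[f]_r^r=\int_{-T_0}^{T_1}\chi\la|f|^r\ra\dd t$ and $U^\flat=U^{\zeta^\flat}$. By Lemma \ref{lem.jost}, $U^\flat$ differs from the free wave in \eqref{defM} by $O(\sum|\zeta_n|n^{-2})=O(a)$ in $L^\infty$.

The difference $U-U^\flat$ is the sum of two terms. The first comes from $Z-\zeta$ and is $O(\|Z-\zeta\|)$ in $L^\infty$. The second comes from $\zeta-\zeta^\flat$. It is $O(\eps N^{-2})$ in $L^2$ and $O(\eps N^{-1})$ in $L^\infty$, hence $O(\eps N^{-5/3})$ in $L^3$. In particular $\|U-U^\flat\|_{L^\infty}\lesssim a$, and
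\begin{equation}\label{L6}
[U]_2+[U^\flat]_2\lesssim a,\qquad[U]_6+[U^\flat]_6\lesssim a\cM^{1/3},\qquad[U]_4^4\leq[U]_2[U]_6^3\lesssim a^4\cM .
\end{equation}
Now \eqref{eqZ} and \eqref{F3} give $\|Z(t)-\zeta\|\lesssim a^2\cM^{1/2}$, which contains the second bound in \eqref{loop1}. Since $a^2\leq\eps N^{-5/3}=b/a$, we deduce
\begin{equation}\label{L3}
[U-U^\flat]_3\lesssim(b/a)\cM^{1/2}.
\end{equation}
By H\"older's inequality,
$$\int_{-T_0}^{T_1}\|F-G(U^\flat)^2\|_{L^2}\dd t\lesssim a^3+[U]_6^3+[U-U^\flat]_3\,[U+U^\flat]_6\lesssim b\cM .$$
The times outside $[-T_0,T_1]$ contribute $O(a\nu^{2p})$ to $B(\zeta^\flat)$. This proves \eqref{loop1}.

$\bullet$ {\it The energy balance.} Inserting \eqref{loop1} in $\|w\|^2$ would give the error $\eps b\cM$, which is too large. We gain the factor $a/\eps$ by an integration by parts in time. By \eqref{UZ},
$$\sum_n\Re(Z_n\psi_n)e_n=\dot U-Y,\qquad Y:=\sum_n\om_n^{-1}\Im(Z_n\e^{i\om_nt}\dot\phi_n)e_n .$$
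Define $Y^\flat$ in the same way, with $\zeta^\flat$ in place of $Z$. As for $U$, we have $\|Y\|_{L^2}+\|Y^\flat\|_{L^2}\lesssim a$, and $Y-Y^\flat$ satisfies \eqref{L3}. Let
$$\mathcal P(t,y)=\int_0^y\big(g(q(t)+y')-g(q(t))-V(t)y'\big)\dd y' .$$
Then \eqref{eqZ} gives
$$\frac12\frac{\mathrm d}{\mathrm dt}\|Z\|^2=-\la(\dot U-Y)F\ra=-\frac{\mathrm d}{\mathrm dt}\la\mathcal P(t,U)\ra+\la(\partial_t\mathcal P)(t,U)\ra+\la YF\ra .$$
At both ends of the interval, $\mathcal P(t,U)=O(\nu^{2p+2})$. Expanding the polynomial $\mathcal P$ and using \eqref{loop0},
$$\big|(\partial_t\mathcal P)(t,U)-\tfrac13\dot GU^3\big|\lesssim\chi\,(a^2U^2+U^4).$$
With \eqref{F3} and \eqref{L6}, we obtain
$$\frac12\|w\|^2-\frac12\|Z(-T_0)\|^2=\int_{-T_0}^{T_1}\big\la\tfrac13\dot GU^3+GYU^2\big\ra\dd t+O(ab\cM).$$
By \eqref{L6}, \eqref{L3} and H\"older's inequality with exponents $3,6,2$, replacing $(U,Y)$ by $(U^\flat,Y^\flat)$ costs $O(ab\cM)$. Extending the integral to $\R$ then costs $O(a^2\nu^{2p})$. The resulting integral is
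$$-\int_\R G\,\big\la(\dot U^\flat-Y^\flat)(U^\flat)^2\big\ra\dd t=\cC(\zeta^\flat).$$
Finally, \eqref{energy} and \eqref{match} give $(\xi\eta)(T_1)=\|Sw\|^2-\|Z(-T_0)\|^2+O(\eps^2\nu^{2p})$, and \eqref{loop2} follows.

$\bullet$ For \eqref{loop3}, note that $\cA_1(w_1)=\cA_1(\zeta_1)+O(a^3)$, that $\cC(\zeta^\flat)=O(a^3)$ by \eqref{boundC}, and that
\begin{equation}\label{sumA}
\sum_{n\geq2}|\cA_n(w_n)|\lesssim\cE(\zeta)+a^4\cM .
\end{equation}
We conclude with \eqref{adm} and \eqref{worst}.
\end{proof}

\subsection{Transversality}\label{Sect.trans}

\begin{lemm}\label{lem.trans}
In Proposition \ref{prop.loop}, assume that $|\arg\zeta_1-\theta_*|\leq N^{-1/2}$. Let $(\xi',\eta',z')$ solve the equation linearized around $u$, with $\xi'\neq0$ and $|\eta'|+\|z'\|\lesssim\nu^{2p}|\xi'|$ at time $-T_0$. Then at time $T_1$
$$\xi'\neq0,\qquad|\eta'|+\|z'\|\leq N|\xi'| .$$
\end{lemm}

\begin{proof}
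Take $\s=1$. Write the linearized solution as $y+W$, where $y$ is its mean, and let $Z'$ be the amplitudes of $W$. We normalize it by $\xi'(-T_0)=(m\dot\alpha+\ddot\alpha)(-T_0)\asymp\nu$. At time $-T_0$, the quantities $y-\dot\alpha$, $\dot y-\ddot\alpha$ and $Z'$ are then $O(\nu^{2p+1})$.

$\bullet$ With $\Xi=g'(u)-g'(q)$, the linearized equations are
$$\dot Z_n'=-\overline{\psi_n}\la F'e_n\ra,\qquad F':=(g'(u)-V)W+\Xi y,$$
$$\ddot y+(V-m^2)y=-\big(\la g'(u)\ra-V\big)y-\la\Xi W\ra .$$
By \eqref{loop0}, $\|F'\|_{L^2}\lesssim\chi(\nu\|Z'\|+a|y|)$, and the right-hand side of the last equation is $O(\chi^2a^2|y|+\chi^3a\|Z'\|)$. As long as $|y-\dot\alpha|\leq\chi$, Gronwall's lemma and \eqref{ode} give
\begin{equation}\label{tan}
\|Z'\|\lesssim a,\qquad|y-\dot\alpha|+|\dot y-\ddot\alpha|\lesssim a^2/\chi=o(\chi).
\end{equation}
Hence \eqref{tan} holds on $[-T_0,T_1]$.

$\bullet$ The function $U_*^s(t)=\om_1^{-1}\Im\big(\e^{-i\om_1s}\zeta_1\psi_1(t+s)\big)$ solves the linear equation for the mode 1 with the shifted potential $V(t+s)$. The energy identity for this equation gives
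\begin{equation}\label{meln}
\int_\R\dot V(t+s)\,U_*^s(t)^2\dd t=\cA_1(\e^{-i\om_1s}\zeta_1).
\end{equation}
Let $U_*=U_*^0$ and $W_*=\partial_sU_*^s|_{s=0}$. Then $\ddot W_*+(\om_1^2+V)W_*=-\dot VU_*$, and $W_*$ vanishes at $-\infty$. By \eqref{adm} and \eqref{loop0}, $\|U-U_*e_1\|_{L^2}=o(a)$. It follows that $\la F'e_1\ra=\dot VU_*+o(a\chi)$, and therefore $\la We_1\ra=W_*+o(a)$. Consequently
$$\la F\ra=GU_*^2+o(a^2),\qquad\la\Xi\ra=\tfrac12g'''(\alpha)U_*^2+o(a^2),\qquad\la\Xi W\ra=2GU_*W_*+o(a^2).$$

$\bullet$ Consider the variation of the energy of the mean,
$$h=\dot q\dot y+(g(q)-m^2q)y=-\tfrac12(\xi\eta'+\eta\xi')+g(q)y .$$
We have $h(-T_0)=O(\nu^{2p+2})$ and
$$\dot h=-\dot y\la F\ra-\dot q\la\Xi(y+W)\ra=-\tfrac12\ddot VU_*^2-\dot VU_*W_*+o(a^2\chi).$$
Comparing with the derivative of \eqref{meln}, we find
$$h(T_1)=-\tfrac12\,\partial_s\cA_1(\e^{-i\om_1s}\zeta_1)\big|_{s=0}+o(a^2).$$
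As $\theta_*$ is a simple zero, $|h(T_1)|\gtrsim a^2$. At time $T_1$ we have $\eta\asymp\nu$ by \eqref{loop0}, $|\eta'|+\|z'\|\lesssim\nu$ by \eqref{tan}, and $\xi\eta=o(a^2)$ by \eqref{loop3}. Hence $|\xi'|\gtrsim a^2/\nu$. The lemma follows, since $\nu^2/a^2=o(N)$.
\end{proof}

\section{The cascade}\label{Sect.5}

Let $\Pi$ be the restriction of sequences to the indices $n\leq6N$. Given a profile $\rho^\star$, we use the following weighted squared distance to the torus $\{|z|=\rho^\star\}$:
$$\L(z)=\sum_{n\geq1}\varpi_n\big(|z_n|-\rho_n^\star\big)^2,\qquad\varpi_n=1\ \text{ if }n\leq6N,\qquad\varpi_n=N^{2\kappa}\ \text{ if }n>6N .$$
The modes $n>6N$ will not be steered, and the larger weight limits their motion. Our aim in Subsections \ref{Sect.dist} and \ref{Sect.choice} is to prove

\begin{prop}\label{prop.step}
Let $\rho^\star$ be a profile and $\Gamma$ an arc such that
\begin{equation}\label{hyp}
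\L(z^\Gamma)\leq\delta^2,\qquad\big\|\Pi(|z^\Gamma|-\rho^\star)\big\|\geq\frac\delta{10},\qquad\big|\|z^\Gamma\|-\|\rho^\star\|\big|\leq N^{-\kappa}\delta .
\end{equation}
Then there are $t\in[T,3T]$ and an arc $\Gamma^+\subset\Phi^t(\Gamma)$, on which $|\eta|\leq3\nu/2$, such that
$$\L(z^{\Gamma^+})\leq\L(z^\Gamma)-\eps^3N^{-4}.$$
Along the trajectories which go from $\Gamma$ to $\Gamma^+$,
\begin{equation}\label{along}
\|z\|\lesssim\eps,\qquad\sum_{n<N/2}|z_n|^2\lesssim a^2,\qquad\|U\|_{L^\infty}+\dist\big((q,\dot q),\K\big)\lesssim\nu .
\end{equation}
\end{prop}

\subsection{The effect of a turn on the distance to a torus}\label{Sect.dist}
Assume \eqref{hyp}. Write $\zeta(\tau)=\e^{i\om\tau}z^\Gamma$ as $\zeta_n(\tau)=\rho_n\e^{i\theta_n(\tau)}$, with $\theta_n(\tau)=\theta_n(0)+\om_n\tau$; the value $\theta_n(0)$ is arbitrary if $\rho_n=0$. Set
$$d=\rho-\rho^\star,\qquad D_n=\varpi_nd_n,\qquad\beta=d_1/\rho_1,$$
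so that $\|D\|\leq N^\kappa\delta$ and $|\beta|\lesssim\delta/a$. We write $\cE=\cE(z^\Gamma)$, $\cM(\tau)=\cM(\zeta(\tau))$, and
$$\cA(\tau)=\sum_{2\leq n<N/2}\cA_n(\zeta_n(\tau)),\qquad Q(\tau)=\sum_{n\geq1}D_n\Re\big(\e^{-i\theta_n(\tau)}B_n(\zeta^\flat(\tau))\big)-\beta\,\cC(\zeta^\flat(\tau)).$$
The errors and the gain will have the respective sizes
$$\Delta_-=\eps^3N^{-4+6\kappa},\qquad\Delta_+=\eps^3N^{-23/6-\kappa}\geq N^{9\kappa}\Delta_- .$$
Note that $N^\kappa\delta b\leq\Delta_-$ and $N^{2\kappa}a^4\leq\Delta_-$. We say that $\tau\in[T,2T]$ is a {\it good time} if $\theta_1(\tau)=\theta_*$ modulo $2\pi$.

\begin{lemm}\label{lem.turn}
Let $\tau$ be a good time and $\s=\pm1$. Then $\Phi^{\tau+T_0}(\Gamma)$ contains an arc $\Gamma^+$ on which $|\eta|\leq3\nu/2$, such that \eqref{along} holds and
\begin{equation}\label{key}
\L(z^{\Gamma^+})-\L(z^\Gamma)\leq\cA(\tau)+2\s Q(\tau)+CN^{-2\kappa}\cE+C\Delta_-\cM(\tau).
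\end{equation}
\end{lemm}

\begin{proof}
$\bullet$ {\it The new arc.} Let $s_0=N^{-2/3+\kappa}$ and apply Lemma \ref{lem.wait} with $t_\pm=\tau-T_0\pm s_0$. For $\xi_0\in J$, write $t_e=\tau+s-T_0$ and move the origin of time to $\tau+s$. Proposition \ref{prop.loop} and Lemma \ref{lem.trans} apply, with $\zeta=\zeta(\tau+s)$ and $T_1=T_0-s$. In the original time variable, the final time is $\tau+T_0$ for every $\xi_0$. At that time $\s\eta=\nu(1+o(1))$ and, by \eqref{loop3},
$$\xi\eta=\cA_1\big(\rho_1\e^{i(\theta_*+\om_1s)}\big)+o(a^2s_0).$$
At the two endpoints of $J$ we have $s=\pm s_0$. There $\xi$ has opposite signs and $|\xi|\gtrsim a^2s_0/\nu$, which is much larger than $\ell$. By Lemma \ref{lem.trans}, the image of $J$ is a graph over $\xi$ of slope at most $N$. Its restriction to $|\xi|\leq\ell$ is the arc $\Gamma^+$. The bounds \eqref{along} follow from \eqref{wait1} and \eqref{loop0}.

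From now on we consider the trajectory which ends at $\xi=0$. We call {\it negligible} a term which is $O(N^{-2\kappa}\cE+\Delta_-\cM(\tau))$. A translation in \eqref{defM} shows that $\cM(\tau+s)\asymp\cM(\tau)$, and we simply write $\cM$. By \eqref{match}, $\L(z^{\Gamma^+})-\L(Sw)$ is negligible.

$\bullet$ {\it From $\zeta$ to $w$.} With $\theta_n=\theta_n(\tau+s)$,
$$\big||w_n|-\rho_n^\star\big|\leq\big|\e^{-i\theta_n}w_n-\rho_n^\star\big|=\big|d_n+\e^{-i\theta_n}(w_n-\zeta_n)\big| .$$
We square and sum. By \eqref{loop1},
\begin{equation}\label{k1}
\L(w)\leq\L(z^\Gamma)+2\s\sum_nD_n\Re\big(\e^{-i\theta_n}B_n(\zeta^\flat)\big)+C(N^\kappa\delta b+N^{2\kappa}a^4)\cM,
\end{equation}
and the last term is negligible.

$\bullet$ {\it From $w$ to $Sw$.} By \eqref{rn}, the modes $n\geq N/2$ give a negligible contribution to $\L(Sw)-\L(w)$. For $2\leq n<N/2$ we have $\rho_n^\star=0$, so these modes contribute
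\begin{equation}\label{k2}
\sum_{2\leq n<N/2}\cA_n(w_n)=\cA(\tau+s)+O\big(N^{-2\kappa}\cE+N^{2\kappa}\|w-\zeta\|^2\big),
\end{equation}
where the error is negligible.

For the mode 1 we use the conservation of energy. Let $X=\cA_1(w_1)$. Since $\xi(T_1)=0$, \eqref{loop2} and \eqref{sumA} give
$$X=-2\s\,\cC(\zeta^\flat)+O(\cE+ab\cM).$$
We have $|w_1|=\rho_1+O(a^2)$, $|S_1w_1|=|w_1|+O(|X|/a)$ and $\beta=1-\rho_1^\star/\rho_1$. So the mode 1 contributes
$$X\Big(1-\frac{2\rho_1^\star}{|S_1w_1|+|w_1|}\Big)=\beta X+O\Big(\frac{X^2}{a^2}+a^4\Big).$$
Recall that $\cC(\zeta^\flat)=O(a^3)$, $\cE\lesssim\delta^2$ and $b\cM\lesssim\delta$. This contribution therefore equals
\begin{equation}\label{k3}
-2\s\beta\,\cC(\zeta^\flat)+O\Big(\frac\delta a\cE+\delta b\cM+a^4\Big),
\end{equation}
where the error is negligible.

$\bullet$ Adding \eqref{k1}, \eqref{k2} and \eqref{k3}, we get \eqref{key} with $\cA$ and $Q$ evaluated at $\tau+s$. By Lemma \ref{lem.triad}, $|Q'|\lesssim N^\kappa\delta a^2$, so that $s_0|Q'|\lesssim\eps^3N^{-4+4\kappa}$. By \eqref{An} and \eqref{rn},
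$$|\cA'|\lesssim\sum_{n\geq2}nr_n\rho_n^2\lesssim N^\kappa\cE+\eps^2\e^{-N^\kappa}.$$
Thus replacing $\tau+s$ by $\tau$ produces a negligible error.
\end{proof}

\subsection{The choice of the time and of the loop}\label{Sect.choice}
Let $\tau_0$ be the first good time. Let $K=\lfloor T/100\rfloor$, and let $k_1,\dots,k_{10}$ be independent and uniformly distributed in $\{1,\dots,K\}$. Then
$$\tau=\tau_0+\frac{2\pi}{\om_1}(k_1+\dots+k_{10})$$
is a random good time, and $|\E\,\e^{i\Omega\tau}|\leq|K\sin(\pi\Omega/\om_1)|^{-10}$. Let $\bj=(j_n)_{2\leq n\leq2N^2}$ be integers with $1\leq\sum|j_n|\leq6$, and $\bj\cdot\om=\sum j_n\om_n$. Assumption \ref{A2} with $L=2N^2$ gives
\begin{equation}\label{orth}
|\E\,\e^{i(\bj\cdot\om)\tau}|\lesssim N^{-10}.
\end{equation}

\begin{lemm}\label{lem.M}
We have $\E\,\cM(\tau)^2\lesssim1$.
\end{lemm}

\begin{proof}
The term $n=1$ of the free wave in \eqref{defM} is $O(a)$. At a fixed point $(t,x)$, the remaining sum has the form $\sum_{2\leq n\leq N^2}\Re(y_n\e^{i\om_n\tau})$, with $|y_n|\lesssim\rho_n/n$. Expand its sixth power. The terms with $\bj=0$ contribute $O\big((\sum|y_n|^2)^3\big)=O(a^6)$. By \eqref{orth} and \eqref{adm}, the others contribute $O(N^{-10}\nu^6)=O(a^6)$ to the mean.
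\end{proof}

The next lemma is the heart of the construction. It expresses that the energy is essentially the only function of the first $6N$ actions which is preserved by all the principal triads. It is a discrete analogue of the classical description of collision invariants in kinetic theory.

\begin{lemm}\label{lem.Q}
We have $\E\,Q(\tau)^2\gtrsim\Delta_+^2$.
\end{lemm}

\begin{proof}
Let $\tilde D=D-\beta\rho^\flat$, and observe that $\tilde D_1=0$. The function $Q$ is given by \eqref{triads}, with $(\tilde D,\rho^\flat)$ in place of $(D,\rho)$. Only $O(N^4)$ triads occur, and they satisfy $|n_i|\leq2N^2$.

$\bullet$ {\it Orthogonality.} At good times $\e^{i\theta_1}$ is constant. We group the triads according to the vector $\bj$ given by $j_n=\#\{i:n_i=n\}-\#\{i:n_i=-n\}$, $n\geq2$. This gives $Q(\tau)=\sum_\bj Q_\bj\e^{i(\bj\cdot\om)\tau}$, and by \eqref{orth}
$$\E\,Q^2\geq(1-CN^{-6})\sum_\bj|Q_\bj|^2 .$$
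Let $\mathcal I=[N,4N]\cap\Z$, and consider the principal triads $(k,l,-k-l)$ with $k\geq1$, $l\in\mathcal I$, $k+l\leq6N$. If $k\geq2$, the group of such a triad consists of its permutations. If $k=1$, it also contains the permutations of $(-1,l,-1-l)$. This triad is not principal, and it has the same $|c_\bn|$ because $\tilde D_1=0$. In both cases, Lemma \ref{lem.triad} gives $|Q_\bj|\gtrsim|c_\bn|$. Each group arises from at most two pairs $(k,l)$. Hence, with $f_n=\om_n\tilde D_n$,
\begin{equation}\label{Sigma}
\E\,Q^2\gtrsim\Sigma:=\sum_{k,l}c_{k,l}^2,\qquad c_{k,l}=\frac{f_{k+l}\rho_k\rho_l-f_k\rho_l\rho_{k+l}-f_l\rho_k\rho_{k+l}}{kl(k+l)} .
\end{equation}

$\bullet$ {\it The modes in $\mathcal I$.} The numbers $c_{k,l}$ do not change if $f_n$ is replaced by $\tilde f_n=f_n-\lambda n\rho_n$, with $\lambda\in\R$. For $n\in\mathcal I$ we have $\rho_n\asymp\nu$, and we set $y_n=\tilde f_n/\rho_n$. When $k,l,k+l\in\mathcal I$,
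$$|c_{k,l}|\asymp\nu^3N^{-3}|y_{k+l}-y_k-y_l| .$$
By Lemma \ref{lem.cauchy}, we can choose $\lambda$ so that
\begin{equation}\label{inI}
\sum_{n\in\mathcal I}y_n^2\lesssim\nu^{-6}N^5\,\Sigma,\qquad\text{and thus}\qquad\sum_{n\in\mathcal I}\frac{\tilde f_n^2}{n^2}\lesssim\nu^{-4}N^3\,\Sigma .
\end{equation}

$\bullet$ {\it The other modes.} For $n<N$ we use the pairs $(k,l)=(n,l)$ with $N\leq l\leq2N$. For $4N<n\leq6N$ we use the pairs $(n-l,l)$ with $2N\leq l\leq3N$. In both cases, the two other indices $n',n''$ of the triad belong to $\mathcal I$ and depend injectively on $l$, and
$$\frac{|\tilde f_n|}n\lesssim\nu^{-2}N^2|c_{k,l}|+\frac{\rho_n}n\big(|y_{n'}|+|y_{n''}|\big).$$
We square, average in $l$, and sum in $n$. With \eqref{adm}, \eqref{inI} and $a^2N/\nu^2=N^{2\kappa}$, this gives
\begin{equation}\label{all}
\sum_{n\leq6N}\frac{\tilde f_n^2}{\om_n^2}\lesssim\nu^{-4}N^3\,\Sigma+\frac{a^2}N\sum_{n\in\mathcal I}y_n^2\lesssim\nu^{-4}N^{3+2\kappa}\,\Sigma .
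\end{equation}

$\bullet$ {\it The energy constraint.} Let $\rho_n^\sharp=n\rho_n/\om_n$. The left-hand side of \eqref{all} is the squared norm of
\begin{equation}\label{vec}
\Pi\big(d-(\beta+\lambda)\rho^\sharp\big)+\beta\,\Pi(\rho^\sharp-\rho).
\end{equation}
By \eqref{adm}, $\|\rho^\sharp-\rho\|\leq2m^2\rho_1$. So the second term has norm at most $2m^2|d_1|\leq\|\Pi d\|/50$. Next, \eqref{hyp} gives
$$2\sum_n\rho_nd_n=\|\rho\|^2-\|\rho^\star\|^2+\|d\|^2=o(\eps\delta),\qquad\|(1-\Pi)d\|\leq N^{-\kappa}\delta .$$
Hence $\sum_{n\leq6N}\rho_n^\sharp d_n=o(\eps\delta)$. As $\|\Pi\rho^\sharp\|\asymp\eps$, the first term in \eqref{vec} has norm at least $\|\Pi d\|-o(\delta)$, whatever the value of $\lambda$. Since $\|\Pi d\|\geq\delta/10$, the norm of \eqref{vec} is at least $\delta/20$. Now \eqref{Sigma} and \eqref{all} give $\E\,Q^2\gtrsim\nu^4N^{-3-2\kappa}\delta^2=\Delta_+^2$.
\end{proof}

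\begin{proof}[Proof of Proposition \ref{prop.step}]
It suffices to find a good time and a sign for which the right-hand side of \eqref{key} is at most $-\Delta_-$.

$\bullet$ Assume that $\cE\leq N^{-\kappa}\Delta_+$. By Lemmas \ref{lem.M} and \ref{lem.Q}, there is a good time such that $|Q(\tau)|\geq c\Delta_+\cM(\tau)$. Choose $\s$ so that $\s Q(\tau)<0$. Since $|\cA|\leq3\cE$ and $\cM\geq1$, the right-hand side of \eqref{key} is at most $-c\Delta_+\leq-\Delta_-$.

$\bullet$ Assume that $\cE>N^{-\kappa}\Delta_+$. In this case we use the linear term. Let $\cE_*=r_k\rho_k^2$ be the largest of the numbers $r_n\rho_n^2$, $2\leq n<N/2$. By \eqref{rn}, $\cE\leq N^\kappa\cE_*+\Delta_-$, so that $\cE_*\geq N^{-\kappa}\cE/2$. The weight
$$\mathrm w(\tau)=1+\cos(2\theta_k(\tau)+\vartheta_k)$$
takes its values in $[0,2]$ and has mean $1+o(1)$. By \eqref{An}, \eqref{orth} and $\sum r_n\leq1/10$,
$$\E(\mathrm w\cA)=2\sum_{2\leq n<N/2}r_n^2\rho_n^2-|A_k|\cE_*+O(N^{-10}\cE)\leq-\frac12\cE_* .$$
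Also $\E(\mathrm w\cM)\lesssim1$ by Lemma \ref{lem.M}. So there is a good time such that
$$\cA(\tau)+C\Delta_-\cM(\tau)\leq-\tfrac13\cE_*+C'\Delta_- .$$
Choose $\s$ so that $\s Q(\tau)\leq0$. Both $N^{-2\kappa}\cE$ and $\Delta_-$ are $o(\cE_*)$, so the right-hand side of \eqref{key} is at most $-\cE_*/4\leq-\Delta_-$.
\end{proof}

\subsection{Moving the torus to infinity}\label{Sect.iter}
For a unit vector $\gamma=\Pi\gamma$, set
$$\dev(\rho,\gamma)=\big\|\Pi\rho-\|\Pi\rho\|\gamma\big\| .$$
By the triangle inequality,
\begin{equation}\label{dev}
\dev(\rho,\gamma)\leq2\|\Pi\rho-\lambda\gamma\|\qquad\text{for all }\lambda\geq0 .
\end{equation}
By a {\it turn} we now mean an application of Proposition \ref{prop.step}.

\begin{lemm}\label{lem.macro}
Let $\Gamma$ be an arc and $\rho=|z^\Gamma|$. Assume that $\dev(\rho,\gamma)\leq\delta$, and that $\rho^\star=\|\Pi\rho\|\gamma+(1-\Pi)\rho$ is a profile. After at most $N^{4/3}/\eps$ turns (possibly none), we reach an arc $\Gamma^+$ such that $\rho^+=|z^{\Gamma^+}|$ is admissible and
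$$\dev(\rho^+,\gamma)\leq\delta/5,\qquad\|(1-\Pi)(\rho^+-\rho)\|\leq N^{-\kappa}\delta .$$
\end{lemm}

\begin{proof}
Initially $\L\leq\delta^2$ and $\|z^\Gamma\|=\|\rho^\star\|$. We apply Proposition \ref{prop.step}, with this fixed profile, as long as the second condition in \eqref{hyp} holds. The first condition persists because $\L$ decreases. The third persists by \eqref{energyarc}, because each new arc lies in an image of $\Gamma$ under the flow. As $\L\geq0$, there are at most $\delta^2/(\eps^3N^{-4})=N^{4/3}/\eps$ turns. At the end $\|\Pi(\rho^+-\rho^\star)\|<\delta/10$ and $\L\leq\delta^2$, and we conclude with \eqref{dev}.
\end{proof}

Let $\bar\rho^N$ be the sequence of norm $\eps$ which equals $a$ for $n=1$, is constant and positive for $N/2\leq n\leq4N$, and vanishes elsewhere. The constant is $(\sqrt{2/7}+o(1))\nu$, so $\bar\rho^N$ is a profile. We keep $\eps$ fixed and set $N_j=(3/2)^jN_0$. An index $j$ on the other parameters refers to the scale $N_j$.

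\begin{prop}\label{prop.iter}
Let $1\leq j_*\leq\infty$, and assume that $(\eps,N_j)$ satisfies Assumption \ref{A3} for $0\leq j<j_*$. Let $\Gamma_0$ be an arc at scale $N_0$ such that
\begin{equation}\label{start}
\big\||z^{\Gamma_0}|-\bar\rho^{N_0}\big\|\leq\delta_0/2 .
\end{equation}
Then there are times $0=t_0<t_1<\cdots$ and arcs $\Gamma_j$ at scale $N_j$ such that, for $j<j_*$,
$$\Gamma_{j+1}\subset\Phi^{t_{j+1}-t_j}(\Gamma_j),\qquad N_j^{91}\leq t_{j+1}-t_j\leq N_j^{94}/\eps,$$
and the trajectories from $\Gamma_j$ to $\Gamma_{j+1}$ satisfy \eqref{along} with $N=N_j$. For each of these arcs, there is $\lambda_j\in[0.98,1.01]$ such that $\rho^j=|z^{\Gamma_j}|$ satisfies
\begin{equation}\label{induc}
\big\|\one_{n\leq4N_j}\,\rho^j-\lambda_j\bar\rho^{N_j}\big\|\leq\frac{\delta_j}2,\qquad\big\|\one_{n>4N_j}\,\rho^j\big\|\leq\delta_0+C\eps\sum_{i<j}N_i^{-\kappa}.
\end{equation}
\end{prop}

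\begin{proof}
For $j=0$, \eqref{induc} follows from \eqref{start}. We take $N_*$ so large that $\delta_0+C\eps\sum_{i\geq0}N_i^{-\kappa}\leq\eps/10$; the constant $C$ will be absolute. Suppose that $\Gamma_j$ is constructed, and write $N=N_j$. Since $4N_{j+1}=6N$, the sequences
$$y_s=(1-s)\big(\lambda_j\bar\rho^{N_j}+\one_{4N<n\leq6N}\,\rho^j\big)+s\,\bar\rho^{N_{j+1}},\qquad0\leq s\leq1,$$
are supported in $n\leq6N$. They are nonnegative, they vanish for $2\leq n<N/2$, and
\begin{gather*}
0.69\,\eps\leq\|y_s\|\leq1.02\,\eps,\qquad0.66\,a\leq(y_s)_1\leq1.01\,a,\\
0.43\,\nu\leq(y_s)_n\leq0.55\,\nu\quad\text{for }N\leq n\leq4N .
\end{gather*}
Let $\gamma_s=y_s/\|y_s\|$. Choose a subdivision of $[0,1]$ with $O(\eps/\delta)$ points, such that consecutive vectors $\gamma_s$ differ by at most $\delta/(2\eps)$. We apply Lemma \ref{lem.macro} with each of these vectors in turn.

Let us check its hypotheses at each step, denoting by $\rho$ the current moduli. By \eqref{energyarc}, \eqref{start} and the conservation of energy, $0.99\,\eps\leq\|\rho\|\leq1.01\,\eps$. The previous steps at this scale have changed $(1-\Pi)\rho$ by at most $C(\eps/\delta)N^{-\kappa}\delta=C\eps N^{-\kappa}$. Hence $\|(1-\Pi)\rho\|\leq\eps/10$, and $0.98\,\eps\leq\|\Pi\rho\|\leq1.01\,\eps$. The factor $\|\Pi\rho\|/\|y_s\|$ thus belongs to $[0.96,1.47]$, and $\rho^\star$ is a profile. At the first step, $\dev(\rho,\gamma_0)\leq\delta$ by \eqref{induc} and \eqref{dev}. At the later steps, $\dev(\rho,\gamma_s)\leq\delta/5+1.01\,\delta/2\leq\delta$.

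At the end $\gamma_1=\bar\rho^{N_{j+1}}/\eps$ and $\dev(\rho,\gamma_1)\leq\delta_j/5\leq\delta_{j+1}/2$. This gives \eqref{induc} for $j+1$, with $\lambda_{j+1}=\|\Pi\rho\|/\eps$. The moduli have changed, so there was at least one turn, and $|\eta|\leq3\nu_j/2\leq2\nu_{j+1}$ on the last arc. Its restriction to $|\xi|\leq\ell_{j+1}$ is therefore an arc $\Gamma_{j+1}$ at scale $N_{j+1}$. There were $O(N^{8/3}/\eps)$ turns, each of duration between $N^{91}$ and $3N^{91}$.
\end{proof}

\subsection{Proof of the theorems}\label{Sect.end}
Let $m$ satisfy Assumptions \ref{A1} and \ref{A2}. Given $\eps\in(0,1]$, we choose
$$N_0=\max\big(N_*,(\ln(1/\eps))^{200}\big).$$

\begin{proof}[Proof of Theorem \ref{thm2}]
Since $p\geq100$, Assumption \ref{A3} holds for all the $N_j$. Let $\mathcal O$ be the set of pairs $(f_0,f_1)$ whose coordinate $z$ satisfies $\big\||z|-\bar\rho^{N_0}\big\|<\delta_0/2$. For such a pair, the data $(\mu+f_0,f_1)$ with $|\mu|\leq\ell_0/m\leq\eps^2$ form an arc $\Gamma_0$, since $\xi=\eta=m\mu$ and $z$ is constant.

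Apply Proposition \ref{prop.iter} with $j_*=\infty$. The nonempty compact sets $\Phi^{-t_j}(\Gamma_j)\subset\Gamma_0$ decrease, so they have a common point. Let $u$ be the corresponding solution. Its energy $E$ is positive by \eqref{energyarc}, and it satisfies \eqref{along} with $N=N_j$ on $[t_j,t_{j+1}]$. Since $t_j\to\infty$, this proves (iii).

By (iii) and the conservation of $H$, we have $\frac12\|z(t)\|^2\to E$. For $t\in[t_j,t_{j+1}]$ we have $t\leq2N_j^{94}/\eps$, so that $t^{1/100}<N_j/2$ when $t$ is large. Now (i) follows from \eqref{along}, because $a_j\to0$ and $\om_n/n\to1$. Finally (i) implies (ii) for large $t$. For bounded $t$, (ii) holds because the trajectory is continuous in $\X$ and does not vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
First let $m$ be as above and $E=\eps^2/2$. We choose the initial arc inside the level $H=E$. Let $f=\sum_n\om_n^{-1}\bar\rho_n^{N_0}e_n$, which is a trigonometric polynomial. Then
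$$H(\mu+\lambda f,0)=\frac12\lambda^2\eps^2-\frac12m^2\mu^2+\frac1{2p+2}\big\la(\mu+\lambda f)^{2p+2}\big\ra .$$
For $|\mu|\leq\ell_0/m$ and $|\lambda-1|\leq N_0^{-2}$, we have $\partial_\lambda H\asymp\eps^2$ and $\partial_\mu H=O(\ell_0)$. For $\lambda=1$, we have $H-E=O(\eps^2N_0^{-8})$. So the equation $H=E$ defines a $\mathcal C^1$ function $\lambda(\mu)$ with $|\lambda-1|+|\lambda'|\lesssim N_0^{-4}$. The data $(\mu+\lambda(\mu)f,0)$ form an arc which satisfies \eqref{start}.

The previous proof gives a solution starting on this arc which satisfies (i)--(iii) for positive times. It is smooth, and it is even in $t$ because $\partial_tu(0)=0$. By \eqref{along} it stays within $C\eps$ of $\K$ in $\X$. For $s\geq1$, the $\X^s$ norm of its datum is at most $C_s\eps N_0^{s-1}$, which tends to $0$ with $\eps$.

We turn to the general case. By Lemma \ref{lem.dio}, for almost every $m>0$, the number $m/k$ satisfies Assumptions \ref{A1} and \ref{A2} for all integers $k>m/m_0$. Given $E$, let $k$ be the smallest such integer with $\eps^2:=2Ek^{-2-2/p}\leq1$. We apply \eqref{scaling} to the solution constructed for $m/k$ and $\eps$. The properties (i)--(iii) are preserved. For small $E$, the integer $k$ does not depend on $E$, which gives the last assertion.
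\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{scaling}, we may assume that $m$ satisfies Assumptions \ref{A1} and \ref{A2}. For small $\eps$, Assumption \ref{A3} holds in the range
$$N_0\leq N\leq\bar N:=\eps^{-(2p-1)/(100-p)}.$$
Let $j_*$ be the first index with $N_{j_*}>\bar N$. We apply Proposition \ref{prop.iter} to the arc of data $(\mu+f,0)$, $|\mu|\leq\ell_0/m$, with $f$ as above. These data tend to $0$ in $\X^s$ as $\eps\to0$. One of them is sent by the flow to the point $\xi=0$ of $\Gamma_{j_*}$. By \eqref{induc}, the $\X^s$ norm of that point is at least $c_s\eps\bar N^{s-1}$. This tends to infinity as $\eps\to0$, because $(s-1)(2p-1)>100-p$.
\end{proof}

\appendix

\section{}

We prove the form of the stability of Cauchy's functional equation which was used in Lemma \ref{lem.Q}.

\begin{lemm}\label{lem.cauchy}
There is an absolute constant $C$ such that, for $N$ large enough and every real sequence $(y_n)$ indexed by $\mathcal I=[N,4N]\cap\Z$,
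$$\min_{\lambda\in\R}\sum_{n\in\mathcal I}(y_n-\lambda n)^2\leq\frac CN\sum_{k,\,l,\,k+l\in\mathcal I}(y_{k+l}-y_k-y_l)^2 .$$
\end{lemm}

\begin{proof}
Set $R(k,l)=y_{k+l}-y_k-y_l$. If the statement is false, there are numbers $N\to\infty$ and sequences $y$ such that
$$\sum ny_n=0,\qquad\sum y_n^2=N,\qquad\sum R(k,l)^2=o(N^2).$$
Denote by $\mathrm{Av}$ the average over the integers $l\in[N,3N/2]$, and set
$$\tilde y_n=\mathrm{Av}(y_{n+l}-y_l)\ \text{ if }n\leq5N/2,\qquad\tilde y_n=\mathrm{Av}(y_{n-l}+y_l)\ \text{ if }n>5N/2 .$$
Up to its sign, $y_n-\tilde y_n$ is an average of values of $R$, so $\sum(y_n-\tilde y_n)^2=o(N)$. By the Cauchy-Schwarz inequality, $|\tilde y_n|\leq C$, and $|\tilde y_n-\tilde y_{n'}|\leq C(|n-n'|/N)^{1/2}$ on each of the two ranges.

By the Arzel\`a-Ascoli theorem, along a subsequence $\tilde y_n-Y(n/N)\to0$ uniformly, where $Y$ is piecewise continuous on $[1,4]$. Passing to the limit in the Riemann sums, we get $\int Y^2=1$, $\int xY(x)\dd x=0$, and
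$$Y(x+x')=Y(x)+Y(x')\qquad\text{for almost all }x,x'>1\text{ with }x+x'<4 .$$
Applying $\partial_x\partial_{x'}$ in the sense of distributions shows that $Y'$ is a constant $\lambda$ on $(2,4)$. Applying $\partial_x$ then shows that $Y'=\lambda$ on $(1,3)$. So $Y$ is affine on $(1,4)$, and the functional equation forces $Y(x)=\lambda x$. The condition $\int xY=0$ gives $\lambda=0$, which contradicts $\int Y^2=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arn} V. I. Arnold. Instability of dynamical systems with several degrees of freedom. {\em Soviet Math. Dokl.} 5 (1964), 581--585.

\bibitem{Bam} D. Bambusi. Birkhoff normal form for some nonlinear PDEs. {\em Comm. Math. Phys.} 234 (2003), 253--285.

\bibitem{BG} D. Bambusi and B. Gr\'ebert. Birkhoff normal form for partial differential equations with tame modulus. {\em Duke Math. J.} 135 (2006), 507--567.

\bibitem{Bou96} J. Bourgain. On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE. {\em Internat. Math. Res. Notices} (1996), no. 6, 277--304.

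\bibitem{Bou00} J. Bourgain. Problems in Hamiltonian PDE's. {\em Geom. Funct. Anal.}, Special Volume (2000), 32--56.

\bibitem{CCW} A. Carbery, M. Christ and J. Wright. Multidimensional van der Corput and sublevel set estimates. {\em J. Amer. Math. Soc.} 12 (1999), 981--1015.

\bibitem{Chen1} X. Chen. Infinite cascades for the defocusing cubic half-wave equation on the torus. arXiv:2609.24930.

\bibitem{Chen2} X. Chen. Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus. arXiv:2611.24906.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao. Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. {\em Invent. Math.} 181 (2010), 39--113.

\bibitem{DLS} A. Delshams, R. de la Llave and T. M. Seara. Geometric properties of the scattering map of a normally hyperbolic invariant manifold. {\em Adv. Math.} 217 (2008), 1096--1153.

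\bibitem{GG} P. G\'erard and S. Grellier. The cubic Szeg\H{o} equation and Hankel operators. {\em Ast\'erisque} 389 (2017).

\bibitem{GLS} M. Gidea, R. de la Llave and T. M. Seara. A general mechanism of diffusion in Hamiltonian systems: qualitative results. {\em Comm. Pure Appl. Math.} 73 (2020), 150--209.

\bibitem{GLT} W. Giles, J. S. W. Lamb and D. Turaev. On homoclinic orbits to center manifolds of elliptic-hyperbolic equilibria in Hamiltonian systems. {\em Nonlinearity} 29 (2016), 3148.

\bibitem{Giu} F. Giuliani. Transfers of energy through fast diffusion channels in some resonant PDEs on the circle. arXiv:2009.04228.

\bibitem{GiGu} F. Giuliani and M. Guardia. Arnold diffusion in Hamiltonian systems on infinite lattices. arXiv:2204.10602.

\bibitem{GGMP} F. Giuliani, M. Guardia, P. Mart\'in and S. Pasquali. Chaotic-like transfers of energy in Hamiltonian PDEs. arXiv:2006.09309.

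\bibitem{GJT1} B. Gr\'ebert, T. J\'ez\'equel and L. Thomann. Dynamics of Klein-Gordon on a compact surface near a homoclinic orbit. arXiv:1211.4155.

\bibitem{GJT2} B. Gr\'ebert, T. J\'ez\'equel and L. Thomann. Stability of large periodic solutions of Klein-Gordon near a homoclinic orbit. arXiv:1312.1851.

\bibitem{GR} C. Grotta Ragazzo. Nonintegrability of some Hamiltonian systems, scattering and analytic continuation. {\em Comm. Math. Phys.} 166 (1994), 255--277.

\bibitem{GK} M. Guardia and V. Kaloshin. Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation. {\em J. Eur. Math. Soc.} 17 (2015), 71--149.

\bibitem{Hani} Z. Hani. Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations. {\em Arch. Ration. Mech. Anal.} 211 (2014), 929--964.

\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia. Modified scattering for the cubic Schr\"odinger equation on product spaces and applications. {\em Forum Math. Pi} 3 (2015), e4.

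\bibitem{LL} L. D. Landau and E. M. Lifshitz. {\em Quantum Mechanics: Non-Relativistic Theory}. Third edition, Pergamon Press, 1977.

\bibitem{Ler} L. M. Lerman. Hamiltonian systems with loops of a separatrix of a saddle-center. {\em Selecta Math. Soviet.} 10 (1991), 297--306.

\bibitem{MHO} A. Mielke, P. Holmes and O. O'Reilly. Cascades of homoclinic orbits to, and chaos near, a Hamiltonian saddle-center. {\em J. Dynam. Differential Equations} 4 (1992), 95--126.

\bibitem{Posch} J. P\"oschel. Quasi-periodic solutions for a nonlinear wave equation. {\em Comment. Math. Helv.} 71 (1996), 269--296.

\bibitem{Wayne} C. E. Wayne. Periodic and quasi-periodic solutions of nonlinear wave equations via KAM theory. {\em Comm. Math. Phys.} 127 (1990), 479--528.

\end{thebibliography}

\end{document}
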